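\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Poles of quotients of $L$-functions]{Poles of quotients of $L$-functions and time-frequency localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that for unitary cuspidal automorphic representations $\pi$ of $\GL(n+1)$ and $\pi'$ of $\GL(n)$ over $\Q$, the quotient $L(s,\pi)/L(s,\pi')$ has at least $cT\log T$ poles, counted with multiplicity, between the heights $T$ and $2T$ for all large $T$. The constant $c>0$ is absolute and the order of magnitude is best possible.
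\end{abstract}
\maketitle

\section{Introduction}

In \cite{BP} Bombieri and Perelli took up the problem of showing that an $L$-function $F$ cannot cancel almost all zeros of an independent $L$-function $G$. For a meromorphic function $H$, let $\cN_H(T)$ be the number of its poles with $T<\Im s<2T$, counted with multiplicity. The expected bound is
\begin{equation}\label{goal}
\cN_{F/G}(T)\gg T\log T.
\end{equation}
If $F$ has smaller degree than $G$, this follows by counting zeros. For equal degrees it was proved in \cite{BP} under orthogonality and zero density hypotheses. If $F$ has the larger degree, then it has more than enough zeros to cancel those of $G$, and even the existence of poles is a delicate matter. Booker \cite{Bo} proved that a quotient of cuspidal $L$-functions whose degrees differ by one has infinitely many poles. We prove \eqref{goal} for all these quotients.

\begin{theorem}\label{main}
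There is an absolute constant $c>0$ with the following property. Let $n\ge1$, let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $\GL(n+1)$ and $\GL(n)$ over $\Q$, and let $H(s)=L(s,\pi)/L(s,\pi')$. Then for all $T\ge T_0(\pi,\pi')$
\[
\cN_H(T)\ge cT\log T .
\]
\end{theorem}

Thus a positive proportion of the zeros of $L(s,\pi')$ survive in the quotient. We are not aware of an earlier bound of this order even when $H$ is the $L$-function of a modular form divided by $\zeta(s)$ and the generalized Riemann hypothesis is assumed.

Automorphy is used only to check the assumptions of the following result.

\begin{theorem}\label{general}
Let $H$ be a meromorphic function with the following properties.
\begin{enumerate}[{\rm(i)}]
\item $H(s)=\exp\big(\sum b(n)n^{-s}\big)$ for $\Re s\ge2$, where $b$ is supported on prime powers and $b(n)=O(n^\theta)$ for some $\theta<1/2$.
\item For every $k\ge1$ there is $\kappa_k\ge0$ such that
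\[
\sum_{p\le x}\frac{|b(p^k)|^2\log^2p}{p^k}=\Big(\frac{\kappa_k}2+o(1)\Big)\log^2x\qquad(x\to\infty),
\]
and $\kappa:=\sum_k\kappa_k>1$.
\item $H(s)=X(s)\overline{H(1-\bar s)}$, where in every vertical strip, for large $t=\Im s$, the function $X$ is holomorphic, has no zeros and satisfies $X'(s)/X(s)=-\log t+O(1)$.
\item For every $a>0$ and all large $T$ there is $t\in[T,T+1]$ such that $|H(\sigma+it)|\le\exp(T^{1/2})$ for $|\sigma|\le a$.
\end{enumerate}
Then $\cN_H(T)\ge cT\log T$ for all large $T$, where $c>0$ depends only on the sequence $(\kappa_k)$.
\end{theorem}

Condition (iii) says that $H$ has degree one. The inequality $\kappa>1$ cannot be replaced by $\kappa\ge1$, since Dirichlet $L$-functions satisfy everything else with $\kappa=1$. Theorem \ref{general} also applies to $\zeta(2s-\frac12)/\zeta(s)$. It then says that the multiset of zeros of $\zeta$ is far from being closed under doubling.

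\begin{corollary}\label{double}
Let $m(s)$ be the order of vanishing of $\zeta$ at $s$. For large $T$,
\[
\sum_{T<\Im\rho<2T}\max\big(m(\rho)-m(2\rho-\tfrac12),\,0\big)\gg T\log T,
\]
where $\rho$ runs over the distinct zeros of $\zeta$.
\end{corollary}

Our proof is built on the idea with which Kulikov \cite{Ku} bounded from below the number of nodes in a Fourier interpolation formula. One takes more time-frequency localized functions than there are nodes, finds a linear combination of them that vanishes at the nodes, and uses their almost exponential decay to show that the formula fails for it. Kulikov observed that this recovers the lower bound for the number of zeros of $\zeta$. For us the formula is the residue theorem for $H$, and the nodes are the poles. Each pole costs one linear condition however far it lies from the critical line, and for this reason we need no zero density estimate.

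It remains to find enough places where the formula cannot hold without poles. In the absence of poles, the functional equation would force the pieces of the Dirichlet series around $n=T^{1/2+\delta}$ and $n=T^{1/2-\delta}$ to have the same modulus. After the small primes are factored out, the mean square of the piece around $n=T^u$ is nearly proportional to $u^{\kappa-1}$, so the longer piece is larger. We must show that the excess does not come from a sparse set of heights, and the longer piece is too long for its fourth moment to be computed. However, we can bound a moment of order $20/9$ after discarding the terms that involve a prime power above $T^{1/2}$. This loses a proportion $O(\delta^\kappa)$ of the mean square, while the excess is of order $\delta$.

Let us mention the other work closest to ours. For two Dirichlet $L$-functions the bound \eqref{goal} goes back to Fujii \cite{Fu}, and Murty and Murty \cite{MM} showed that the zeros of two different functions in the Selberg class cannot agree with only $o(T)$ exceptions. When the degrees are equal, counting poles is essentially the same as bounding the symmetric difference of the two sets of zeros. In our case the symmetric difference is trivially large and says nothing about poles. The known results on poles come instead from classification and converse theorems, such as the theorem of Kaczorowski and Perelli \cite{KP} on degree one; see \cite{Bo,R1}, and \cite{R2} for infinitely many poles in degree two. Detecting poles by the rank of a matrix goes back to Kronecker. Recently linear algebra for a finite compression of Weil's Hermitian form was used in \cite{AF} to count simple zeros of $\zeta$ without the Riemann hypothesis. That form is built from the logarithmic derivative, whereas we work with $H$ itself. Treating the small primes as a slowly varying factor is familiar from the work of Selberg and of Bombieri and Hejhal \cite{BH}.

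\section{Localized Dirichlet polynomials}

In this section we use only (i) and (ii). Put $\ell=\log T$ and $\beta(n)=b(n)n^{-1/2}$. Implied constants depend only on $(\kappa_k)$ unless a subscript indicates otherwise. All statements are for $T$ large in terms of $H$ and the other parameters, and $o(1)$ refers to $T\to\infty$.

We write $\E$ for the average over $t\in I=[5T/4,7T/4]$, and $\|\cdot\|_q$ for the corresponding norms. The mean value theorem \cite[Theorem 9.1]{IK} states that
\begin{equation}\label{mvt}
\E\Big|\sum_{n\le N}d(n)n^{-it}\Big|^2=\big(1+O(N/T)\big)\sum_{n\le N}|d(n)|^2 .
\end{equation}
A shift of $t$ does not change $|d(n)|$, so the bounds obtained from \eqref{mvt} are uniform under shifts.

By (i), if $k_0(\frac12-\theta)>1$ then
\begin{equation}\label{high}
\sum_p\sum_{k\ge k_0}|\beta(p^k)|^2\log^2p^k<\infty .
\end{equation}
In particular there is a largest index $k_1$ with $\kappa_{k_1}>0$. Partial summation in (ii), together with \eqref{high}, gives
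\begin{gather}
\sum_{p:\ T^u<p^k\le T^v}|\beta(p^k)|^2=\kappa_k\log\frac vu+o(1)\qquad(0<u<v),\label{mertens}\\
\sum_{p\le T^\eta}\sum_{k\ge1}|\beta(p^k)|^2\Big(\frac{\log p^k}{\ell}\Big)^a=\frac1a\sum_k\kappa_k(k\eta)^a+o(1)\qquad(\eta>0,\ 0<a\le2).\label{smallsum}
\end{gather}

Since $\kappa>1$, we can fix $\delta\in(0,\frac1{30}]$, depending only on $\kappa$, such that
\begin{equation}\label{delta}
\Big(\frac{1+\delta}2\Big)^{\kappa-1}-2\Big(\frac{3\delta}2\Big)^\kappa>\Big(\frac12\Big)^{\kappa-1}.
\end{equation}
Put $u_\pm=\frac12\pm\delta$. Our localized functions will be translates of Ingham's product \cite{In}
\[
K(\tau)=\prod_{j\ge1}\frac{\sin w_j\tau}{w_j\tau},
\]
where $w_j$ is proportional to $j^{-5/4}$ and $\sum w_j=\delta/4$. We have $|z^{-1}\sin z|\le e^{|\Im z|}\min(1,|z|^{-1})$, and for large $|\tau|$ there are $\gg|\tau|^{4/5}$ indices with $w_j|\tau|\ge e$. Hence
\begin{equation}\label{decay}
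|K(\tau)|\ll\exp\Big(\frac\delta4|\Im\tau|-|\tau|^{3/4}\Big)\qquad(\tau\in\mathbb C).
\end{equation}
The function $K$ is real on $\R$, and
\[
W(u)=\frac1{2\pi}\int_\R K(\tau)^2e^{-iu\tau}\,d\tau
\]
is a smooth probability density supported in $[-\delta/2,\delta/2]$.

Let $0<\eta<1/(5k_1)$ be a parameter, and let $\cQ$ be the set of powers $p^k$, $k\ge1$, of the primes $p>T^\eta$. Define $r$ and $r_1$ by
\[
\sum_nr(n)n^{-z}=\exp\Big(\sum_{n\in\cQ}\beta(n)n^{-z}\Big),\qquad
\sum_nr_1(n)n^{-z}=\exp\Big(\sum_{n\in\cQ,\ n\le T^{1/2}}\beta(n)n^{-z}\Big).
\]
The small and the large primes are represented by
\[
P(t)=\sum_{n\le T^{3/5},\ n\notin\cQ}\beta(n)n^{-it},\qquad R(t)=\sum_{n\le T^{3/5}}r(n)n^{-it}.
\]
The two pieces that we want to compare are
\begin{equation}\label{AB}
\begin{split}
A(t)&=\sum_nr(n)n^{-it}\,W\Big(\frac{\log n}\ell-u_+\Big)=\frac1{2\pi}\int_\R R(t+\tau/\ell)e^{iu_+\tau}K(\tau)^2\,d\tau,\\
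B(t)&=\sum_nr(n)n^{-it}\,W\Big(\frac{\log n}\ell-u_-\Big)=\frac1{2\pi}\int_\R R(t+\tau/\ell)e^{iu_-\tau}K(\tau)^2\,d\tau.
\end{split}
\end{equation}
Let $A_1$ be the sum defining $A$ with $r$ replaced by $r_1$. Finally, we measure the size of $R$ near $t$ by
\[
M(t)=\int_\R|R(t+\tau/\ell)|\exp\big(-\tfrac14|\tau|^{3/4}\big)\,d\tau .
\]

\begin{lemma}\label{second}
There are $c_1>0$ and a function $V=V(\eta)$ tending to infinity as $\eta\to0$, both depending only on $(\kappa_k)$, such that for all sufficiently small $\eta$
\[
\|A\|_2+\|M\|_2\ll V^{1/2},\qquad \|A_1\|_2\ge\|B\|_2+c_1V^{1/2},\qquad \E\,A\overline{A_1}=\|A_1\|_2^2+o(1).
\]
\end{lemma}

\begin{proof}
For a measure $\mu$ write $\exp^*\mu=\sum_{j\ge0}\mu^{*j}/j!$. Put
\[
d\mu(u)=\sum_k\kappa_k\one_{u>k\eta}\frac{du}u,\qquad \nu=\exp^*\mu,\qquad \nu_1=\exp^*\big(\mu|_{[0,1/2]}\big).
\]
We claim that for fixed $\eta$ and every continuous $f$ on $[0,\infty)$ vanishing on $[1,\infty)$,
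\begin{equation}\label{limit}
\sum_n|r(n)|^2f\Big(\frac{\log n}\ell\Big)=\int f\,d\nu+o(1),
\end{equation}
and that the same holds with $\nu_1$ in place of $\nu$ if $|r|^2$ is replaced by $|r_1|^2$ or by $r\overline{r_1}$.

Expanding the exponentials, we obtain a sum over the solutions of $n_1\cdots n_j=m_1\cdots m_{j'}\le T$ in elements of $\cQ$, where necessarily $j,j'\le1/\eta$. Group the $j+j'$ variables according to their underlying prime. There are $O_\eta(1)$ possible groupings, and each group has at least two members. A group with $i$ members contributes a factor of at most $\sum_{T^\eta<p\le T}s_p^i$, where $s_p=\sum_{k:\,p^k\le T}|\beta(p^k)|$. By the Cauchy--Schwarz inequality and \eqref{mertens} we have $\sum s_p^2\ll_\eta1$, and by (i) we have $\max s_p=o(1)$. So the solutions with a group of three or more members contribute $o(1)$.

In the remaining solutions the $n_i$ are pairwise coprime and the $m_i$ are one of their $j!$ rearrangements. Dropping the coprimality condition costs another $o(1)$, and we are left with
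\[
\sum_{j\le1/\eta}\frac1{j!}\sum_{n_1,\dots,n_j\in\cQ}|\beta(n_1)\cdots\beta(n_j)|^2f\Big(\frac{\log(n_1\cdots n_j)}\ell\Big).
\]
By \eqref{mertens} this tends to $\int f\,d\nu$. For $|r_1|^2$ and $r\overline{r_1}$ the only change is the restriction $n_i\le T^{1/2}$. This proves the claim. The last assertion of the lemma follows from it and the polarized form of \eqref{mvt}.

Now let $\eta\to0$. We have $\int_x^\infty e^{-v}v^{-1}dv=-\log x-\gamma_0+O(x)$, where $\gamma_0$ is Euler's constant. Therefore, with $V=\Gamma(\kappa)^{-1}\prod_k(e^{\gamma_0}k\eta)^{-\kappa_k}$, for each $z>0$
\[
\frac1V\int e^{-zu}\,d\nu(u)=\frac1V\exp\Big(\int e^{-zu}\,d\mu(u)\Big)\longrightarrow\Gamma(\kappa)z^{-\kappa}.
\]
By the continuity theorem for Laplace transforms \cite[XIII.1]{Fe}, the measures $\nu/V$ converge vaguely to $u^{\kappa-1}du$. Together with \eqref{mvt} and \eqref{limit}, this shows that $A$ and all shifts of $R$ have norm $O(V^{1/2})$. The bound for $M$ follows from Minkowski's inequality.

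Let $d\lambda=\kappa\one_{u>1/2}\,du/u$. Then $\nu_1=\nu*\exp^*(-\lambda)$, which equals $\nu-\nu*\lambda$ on $[0,1]$. Hence on $(\frac12,1)$ the measures $\nu_1/V$ converge to the measure with density
\[
u^{\kappa-1}-\kappa\int_{1/2}^u(u-v)^{\kappa-1}\frac{dv}v\ \ge\ u^{\kappa-1}-2\big(u-\tfrac12\big)^\kappa .
\]
On the support of $W(u-u_+)$ this is at least the left side of \eqref{delta}. On the support of $W(u-u_-)$ the density $u^{\kappa-1}$ is at most the right side of \eqref{delta}. Thus
\[
\lim_{\eta\to0}\lim_{T\to\infty}\|A_1\|_2^2/V>\lim_{\eta\to0}\lim_{T\to\infty}\|B\|_2^2/V,
\]
and both limits depend only on $\kappa$. This gives the remaining assertion.
\end{proof}

The advantage of $A_1$ over $A$ is that we can bound a higher moment.

\begin{lemma}\label{higher}
We have $\|A_1\|_{20/9}\ll_\eta1$.
\end{lemma}

\begin{proof}
For $2\le m\le1/\eta$ let $Q_m(t)$ be the sum of $\beta(n)n^{-it}$ over $n\in\cQ$ with $T^{1/(m+1)}<n\le T^{1/m}$. The polynomial $Q_m^m$ has length at most $T$, and an integer up to $T$ has $O_\eta(1)$ factorizations into elements of $\cQ$. So \eqref{mvt} and \eqref{mertens} give $\|Q_m\|_{2m}\ll_\eta1$, uniformly under shifts.

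The numbers $r_1(n)$ are the coefficients of $\exp(\sum_mQ_m)$. In the expansion of this exponential, a product $Q_{m_1}\cdots Q_{m_j}$ can contribute to $A_1$ only if $\sum1/(m_i+1)<3/5$. There are $O_\eta(1)$ such products. Since $m_i\ge2$, each of them satisfies
\[
\sum_i\frac1{2m_i}\le\frac34\sum_i\frac1{m_i+1}<\frac9{20}.
\]
By H\"older's inequality all its shifts have $L^{20/9}$ norm $O_\eta(1)$. Its contribution to $A_1$ is given by the integral in \eqref{AB} with the product in place of $R$, and Minkowski's inequality finishes the proof.
\end{proof}

Next we show that the small primes vary slowly on a set which carries almost all of the mean square of $A$.

\begin{lemma}\label{slow}
For all sufficiently small $\eta$ there are sets $\cG,\cZ\subset I$ such that $\|A\one_{I\setminus\cG}\|_2\ll\eta^{1/24}V^{1/2}$, the set $\cZ$ has measure $o(T)$, and for $t\in\cG\setminus\cZ$ and all real $\tau$
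\[
|P(t)|\le\ell,\qquad |P(t+\tau/\ell)-P(t)|\ll\eta^{1/24}(1+|\tau|)^{2/3}.
\]
\end{lemma}

\begin{proof}
For a Dirichlet polynomial $Q$ put $\Delta_\tau Q(t)=Q(t+\tau/\ell)-Q(t)$ and
\[
\Psi_Q(t)=\int_\R\frac{|\Delta_\tau Q(t)|^2+|\partial_\tau\Delta_\tau Q(t)|^2}{(1+|\tau|)^{4/3}}\,d\tau .
\]
The inequality $|g(\tau)|^2\le2\int_\tau^{\tau+1}(|g|^2+|g'|^2)$ shows that
\begin{equation}\label{sobolev}
|\Delta_\tau Q(t)|\ll\Psi_Q(t)^{1/2}(1+|\tau|)^{2/3}.
\end{equation}
Write $P=P_1+P_2$, where $P_1$ contains the terms with $n\le T^{1/5}$.

By \eqref{smallsum} and the inequality $|e^{ix}-1|^2\le4|x|^{1/6}$, the squared moduli of the coefficients of $\Delta_\tau P_1$ sum to $O((\eta|\tau|)^{1/6})$. For $\partial_\tau\Delta_\tau P_1$ they sum to $O(\eta^2)$. The products of these two polynomials with $A$ have length at most $T^{4/5}$. Since $A$ and $P_1$ involve disjoint sets of primes, the sum on the right side of \eqref{mvt} factors for each product. Integrating over $\tau$ we get
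\[
\E\,|A|^2\Psi_{P_1}\ll\eta^{1/6}V .
\]
So the set $\cG=\{t\in I:\Psi_{P_1}(t)\le\eta^{1/12}\}$ satisfies the first assertion.

The prime powers $p^k$ in $P_2$ lie in $(T^{1/5},T^{3/5}]$ and have $p\le T^\eta$, so that $k>k_1$. By \eqref{high} and \eqref{mertens} the sum of $|\beta(p^k)|^2$ over them is $o(1)$, and hence $\E\Psi_{P_2}=o(1)$. Also $\E|P|^2\ll\ell$, by \eqref{smallsum} with $a=1$. Therefore the set $\cZ$ where $\Psi_{P_2}>\eta^{1/12}$ or $|P|>\ell$ has measure $o(T)$. It remains to apply \eqref{sobolev} to $P_1$ and $P_2$.
\end{proof}

We combine the three lemmas into the statement needed for the dimension count.

\begin{corollary}\label{good}
There is $c_2>0$, depending only on $(\kappa_k)$, with the following property. For every $\eps\in(0,1)$ there are $\eta,c_3>0$, depending only on $\eps$ and $(\kappa_k)$, such that the set of $t\in I$ satisfying
\begin{gather}
|P(t)|\le\ell,\qquad|P(t+\tau/\ell)-P(t)|\le\eps(1+|\tau|)^{2/3}\quad(\tau\in\R),\label{g1}\\
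|A(t)|-|B(t)|\ge c_2M(t)+1\label{g2}
\end{gather}
has measure at least $c_3T$.
\end{corollary}

\begin{proof}
By Lemma \ref{second} we can choose $c_2$, independent of $\eta$, with $c_2\|M\|_2\le\frac14c_1V^{1/2}$. By Lemma \ref{slow} we can then take $\eta$ so small that \eqref{g1} holds on $\cG\setminus\cZ$ and $\|A\one_{I\setminus\cG}\|_2+1\le\frac14c_1V^{1/2}$. Put $Y=|A|\one_\cG-|B|-c_2M-1$. The Cauchy--Schwarz inequality and Lemma \ref{second} give
\begin{align*}
\E\,|A_1|Y&\ge|\E\,A\overline{A_1}|-\|A_1\|_2\big(\|A\one_{I\setminus\cG}\|_2+\|B\|_2+c_2\|M\|_2+1\big)\\
&\ge\tfrac12c_1V^{1/2}\|A_1\|_2-o(1)\ge\tfrac12c_1^2V-o(1)\ge1 .
\end{align*}
Since $Y\le|A|$, H\"older's inequality yields
\[
1\le\|A_1\|_{20/9}\,\|A\|_2\,\big(\E\one_{Y>0}\big)^{1/20}.
\]
By Lemmas \ref{second} and \ref{higher} the set $\{Y>0\}$ has measure $\gg_\eta T$. It is contained in $\cG$, and \eqref{g2} holds on it. Removing $\cZ$ gives the result.
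\end{proof}

\section{Proofs of the theorems}

\subsection*{Proof of Theorem \ref{general}}
Let $\eps\in(0,1)$ be a constant to be chosen below, and take $\eta$ from Corollary \ref{good}. We call $t\in I$ \emph{good} if it satisfies \eqref{g1} and \eqref{g2}.

Choose heights $T_1\in[T,T+1]$ and $T_2\in[2T-1,2T]$ as in (iv) with $a=81$, and let $\Omega$ be the rectangle $|\Re s-\frac12|<80$, $T_1<\Im s<T_2$. The functional equation implies that $|X|=1$ on the critical line. So by (iii), in the closure of $\Omega$,
\begin{equation}\label{X}
|X(s)|\ll_HT^{1/2-\Re s},\qquad
\frac{X(\frac12+it+i\tau/\ell)}{X(\frac12+it)}=e^{-i\tau}+O_H(|\tau|/\ell).
\end{equation}
In particular $H$ has no poles on $\partial\Omega$. For $t,t'\in I$ put
\[
K_t(s)=K\big(-i\ell(s-\tfrac12-it)\big),\qquad
S(t,t')=\frac\ell{2\pi i}\int_{\partial\Omega}H(s)\,T^{u_+(s-1/2-it)}K_t(s)K_{t'}(s)\,ds .
\]
By \eqref{decay},
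\begin{equation}\label{Kt}
|K_t(s)|\ll T^{\delta|\Re s-1/2|/4}\exp\big(-(\ell|\Im s-t|)^{3/4}\big).
\end{equation}

We first express $S(t,t')$ through $P$ and $R$. Consider the entire function
\[
D(s)=\exp\Big(\sum_{n\le T^{3/5},\ n\notin\cQ}b(n)n^{-s}\Big)\sum_{n\le T^{3/5}}r(n)n^{1/2-s}.
\]
It satisfies $D(\frac12+it)=e^{P(t)}R(t)$, and by (i) we have $|D(s)|\le\exp(O_H(T^{1/5}))$ for $\Re s\ge\frac12$. The Dirichlet series of $H$ and $D$ agree for $n\le T^{3/5}$. Both are dominated coefficientwise by $\exp(\sum|b(n)|n^{-s})$, which converges at $s=2$. Consequently
\[
|H(s)-D(s)|\ll_HT^{-\frac35\cdot78.5}=o(T^{-47})\qquad(\Re s=80.5).
\]
Replace $H(s)$ by $D(s)$ on the right side of $\Omega$, and by $X(s)\overline{D(1-\bar s)}$ on the left side. By \eqref{X} and \eqref{Kt} this changes $S(t,t')$ by
\[
\big(T^{80(u_++\delta/2)}+T^{80(u_-+\delta/2)}\big)\,o(T^{-47})=o(T^{-3}),
\]
because $u_++\delta/2\le11/20$. Then move both vertical sides to the critical line. All horizontal segments, including the sides of $\Omega$, contribute $o(T^{-3})$, since on them the last factor in \eqref{Kt} is at most $\exp(-T^{3/4})$. Writing $s_\tau=\frac12+it+i\tau/\ell$ and $h=\ell(t'-t)$, we arrive at
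\begin{equation}\label{S}
S(t,t')=\frac1{2\pi}\int_{\ell(T_1-t)}^{\ell(T_2-t)}\Big(D(s_\tau)-X(s_\tau)\overline{D(s_\tau)}\Big)e^{iu_+\tau}K(\tau)K(\tau-h)\,d\tau+o(T^{-3}),
\end{equation}
uniformly in $t,t'\in I$.

Now let $t$ be good. By \eqref{g1} we have $|e^{P(t)}|\ge1/T$ and
\begin{equation}\label{ratio}
\big|e^{P(t+\tau/\ell)-P(t)}-1\big|\le\eps\exp\big((1+|\tau|)^{2/3}\big).
\end{equation}
From \eqref{decay} we get $|K(\tau)K(\tau-h)|\ll\exp(-\frac12|\tau|^{3/4}-\frac12|h|^{3/4})$. Since $3/4>2/3$, this decay absorbs the growth in \eqref{ratio}, and \eqref{S} gives
\begin{equation}\label{off}
|e^{-P(t)}S(t,t')|\le CM(t)\exp\big(-\tfrac12(\ell|t-t'|)^{3/4}\big)+T^{-2},
\end{equation}
where $C$ depends only on $\kappa$.

For $t'=t$ we use \eqref{ratio} and \eqref{X} to replace $D(s_\tau)$ by $e^{P(t)}R(t+\tau/\ell)$ and $X(s_\tau)$ by $X(s_0)e^{-i\tau}$ in \eqref{S}. Then we extend the integral to $\R$. The total error is at most $(C'\eps+o(1))|e^{P(t)}|M(t)+T^{-3}$, where $C'$ depends only on $\kappa$. Since $u_+-1=-u_-$, formula \eqref{AB} identifies the main term as
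\[
e^{P(t)}A(t)-X(s_0)\,\overline{e^{P(t)}B(t)} .
\]
Fix $\eps$ with $C'\eps\le c_2/4$. Then \eqref{g2} gives
\begin{equation}\label{diag}
|e^{-P(t)}S(t,t)|\ge\tfrac12c_2M(t)+\tfrac12 .
\end{equation}

We can now count dimensions. Choose a constant $\Lambda\ge1$ such that
\[
2C\sum_{m\ge1}\exp\big(-\tfrac12(m\Lambda)^{3/4}\big)\le\tfrac12c_2,
\]
and let $t_1,\dots,t_J$ be a maximal family of good points with mutual distances at least $\Lambda/\ell$. By Corollary \ref{good},
\[
\frac{c_3}{2\Lambda}\,T\ell\le J\le T\ell .
\]
Suppose that $H$ has fewer than $J$ poles in $\Omega$, counted with multiplicity. Then there are numbers $x_j$, not all zero, such that the entire function $\Phi=\sum_jx_jK_{t_j}$ vanishes at each of these poles to at least the order of the pole. After rescaling and relabelling, $x_1=1$ and $|x_j|\le1$ for all $j$. The function $H\Phi$ is holomorphic on the closure of $\Omega$, so Cauchy's theorem gives $\sum_jx_jS(t_1,t_j)=0$. By \eqref{diag} and \eqref{off},
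\[
\tfrac12c_2M(t_1)+\tfrac12\le\sum_{j\ge2}|e^{-P(t_1)}S(t_1,t_j)|\le\tfrac12c_2M(t_1)+JT^{-2}.
\]
Since $JT^{-2}\le\ell/T$, this is impossible for large $T$. Hence $\cN_H(T)\ge J$, and the theorem holds with $c=c_3/(2\Lambda)$. \qed

\subsection*{Proof of Theorem \ref{main}}
We verify (i)--(iv) more generally for
\begin{equation}\label{product}
H(s)=\prod_jL(s,\pi_j)^{e_j},\qquad\sum_je_jn_j=1,\qquad\sum_je_j^2>1,
\end{equation}
where the $e_j$ are integers and the $\pi_j$ are finitely many pairwise non-isomorphic unitary cuspidal representations of $\GL(n_j)$ over $\Q$. Write $\log L(s,\pi_j)=\sum_{p,k}a_j(p^k)k^{-1}p^{-ks}$, so that $b(p^k)=k^{-1}\sum_je_ja_j(p^k)$.

The bound $|a_j(p^k)|\le n_jp^{k\theta_j}$ with $\theta_j=\frac12-\frac1{n_j^2+1}$, see \cite[Appendix]{RS}, gives (i). The functional equations and Stirling's formula give (iii). Each $L(s,\pi_j)$ has $O_H(\log T)$ zeros with ordinates in $[T-1,T+2]$, so some $t\in[T,T+1]$ is at distance $\gg_H1/\log T$ from all ordinates. At this height the partial fraction expansion \cite[Proposition 5.7]{IK} and the functional equation give $H'/H=O_{H,a}(\log^2T)$ for $|\sigma|\le a$. Integrating from $\sigma=2$ we get (iv).

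For (ii) we need two known results. First, the Rankin--Selberg function $L(s,\pi_i\times\widetilde\pi_j)$, with the ramified factors removed, has a simple pole at $s=1$ if $i=j$, and is holomorphic and nonzero there otherwise \cite{JS,MW,Sh}. Differentiating its logarithm twice, we find that
\[
\sum_{p\ \mathrm{unramified}}\ \sum_{k\ge1}\frac{k\,a_i(p^k)\overline{a_j(p^k)}\log^2p}{p^{k(1+z)}}=\frac{\one_{i=j}}{z^2}+O_H(1)\qquad(z\to0^+).
\]
Second, for every $k\ge2$
\[
\sum_p\frac{|a_j(p^k)|^2\log^2p}{p^k}<\infty .
\]
This is Hypothesis H of Rudnick and Sarnak. It was proved for $n_j\le3$ in \cite{RS}, for $n_j=4$ by Kim \cite{Ki}, and in general by Jiang \cite{Ji}. It gives $\kappa_k=0$ for $k\ge2$. Combined with the pointwise bound for large $k$, it also shows that the terms with $k\ge2$ in the Rankin--Selberg sum are bounded. Therefore
\[
\sum_p\frac{|b(p)|^2\log^2p}{p^{1+z}}=\frac1{z^2}\sum_je_j^2+O_H(1),
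\]
and Karamata's Tauberian theorem \cite[XIII.5]{Fe} gives (ii) with $\kappa_1=\sum e_j^2$.

For $H=L(s,\pi)/L(s,\pi')$ the sequence $(\kappa_k)$ is $(2,0,0,\dots)$, so the constant in Theorem \ref{general} is absolute. \qed

\subsection*{Proof of Corollary \ref{double}}
Let $H(s)=\zeta(2s-\frac12)/\zeta(s)$. The sum in the corollary is $\cN_H(T)$. We have $b(p^k)=-1/k$ for odd $k$ and $b(p^k)=(2p^{k/4}-1)/k$ for even $k$. So (i) holds with $\theta=1/4$, and by Mertens' theorem (ii) holds with $(\kappa_k)=(1,1,0,\dots)$. If $\zeta(s)=\chi(s)\zeta(1-s)$, then (iii) holds with $X(s)=\chi(2s-\frac12)/\chi(s)$. Condition (iv) is checked as above. \qed

\section{Concluding remarks}

We close with some comments on what the argument does and does not give.

\begin{enumerate}[{(1)}]
\item Since we verified the assumptions for all products \eqref{product}, we have a dichotomy. A product of integer powers of unitary cuspidal $L$-functions over $\Q$ of total degree one either is a vertical shift of a primitive Dirichlet $L$-function (possibly $\zeta$), or has $\gg T\log T$ poles. For such products this is a stable form of the classification in \cite{KP}: nothing new appears if we allow $o(T\log T)$ poles.

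\item As in \cite{BP}, zeros are compared with their multiplicities, so a double zero of $L(s,\pi')$ which is a simple zero of $L(s,\pi)$ is counted. If almost all zeros of $L(s,\pi')$ are simple, as is conjectured, then Theorem \ref{main} shows that $L(\rho,\pi)\ne0$ for a positive proportion of the zeros $\rho$ of $L(s,\pi')$. We have not proved this last statement unconditionally.

\item The constant $c$ that the proof produces is very small, and we have not tried to compute it.
\end{enumerate}

The bound \eqref{goal} remains open when the degree of $F$ exceeds that of $G$ by two or more. For a quotient of degree two the functional equation pairs the pieces around $T^{1-\delta}$ and $T^{1+\delta}$, and the second is too long for \eqref{mvt}. The difficulty is not only technical. The product of the $L$-functions of two different nontrivial primitive characters is entire and satisfies the degree two analogue of (i)--(iv) with $\kappa=2$. A proof for a quotient such as $L(s,\mathrm{sym}^2f)/\zeta(s)$ must therefore use more about the coefficients than their mean square.

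\end{document}
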